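\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
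\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tG}{\widetilde{G}}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Manin's conjecture for linear groups over function fields]{Manin's conjecture for compactifications of linear groups over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be an extension of a connected reductive group by a split unipotent group over a global function field. We prove Manin's conjecture, with Peyre's constant, for every smooth projective bi-equivariant compactification of $G$. There is no condition on the characteristic or on the singularities of the boundary. More precisely, we obtain an asymptotic formula and an equidistribution theorem for the rational points of each multidegree. The main step concerns automorphic characters of order $p$. These need not factor through a commutative algebraic quotient of $G$, and we control them by expressing them as residues of differential forms.
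\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
\subsubsection{Equivariant compactifications over number fields}
Manin's conjecture \cite{FMT,BM}, as refined by Peyre \cite{Pe1}, predicts the number of rational points of bounded height on a variety in terms of its geometry. When the variety compactifies an algebraic group $G$, the problem can be studied through automorphic functions on $G$. Over number fields, this approach has settled the cases of tori \cite{BT} and vector groups \cite{CLT}, of wonderful compactifications \cite{STT,GMO}, and of bi-equivariant compactifications of unipotent groups \cite{ST}. The recent preprint \cite{MC} treats equivariant compactifications of solvable groups, of semisimple groups and of some spherical spaces, again over number fields.

\subsubsection{Global function fields}
Over the function field of a curve over a finite field, the conjecture counts sections of a fibration over the curve (see \cite{Pe2,LT}). Here it has been established for flag varieties \cite{Pe2} and toric varieties \cite{Bo}. Alfaraj \cite{Al} proved it for compactifications of $\Ga^n$ with strict normal crossings boundary, and for forms of $\Ga^n$ under further assumptions.

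For noncommutative unipotent groups, several tools from characteristic zero are missing. Kirillov's orbit method, on which \cite{ST} rests, fails in small characteristic, and one cannot appeal to resolution of singularities. Moreover, there are more automorphic characters than the abelianization of the group accounts for (Example \ref{exotic}), and each of them could contribute to the main term. Our aim is to prove the conjecture for these groups, and for extensions of arbitrary reductive groups by them.

\subsection{Main conjecture and results}
Let $C$ be a smooth projective geometrically connected curve of genus $g_C$ over a finite field $\F_q$ of characteristic $p$. Let $F=\F_q(C)$, with ring of adeles $\A$ and separable closure $F_s$. Let $X$ be a smooth projective variety over $F$ such that $X(F)\neq\emptyset$ and $X_s=X_{F_s}$ is rational. We put $N=\Hom(\Pic X,\Z)$ and denote its rank by $\rho$.

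For a Galois lattice $M$, let $L(s,M)=\prod_vL_v(s,M)$ be its Artin $L$-function and $L^*(M)$ the leading coefficient at $s=1$. An adelic metric on $-K_X$ defines a height $H$ on $X(F)$, measures $\tau_v$ on $X(F_v)$, and the Tamagawa measure
$$\tau=q^{(1-g_C)\dim X}L^*(\Pic X_s)\prod_v L_v(1,\Pic X_s)^{-1}\tau_v$$
on $X(\A)$. We write $\overline{X(F)}$ for the closure of $X(F)$ in $X(\A)$, and we set
$$\alpha^*(X)=\int_{\mathrm{Eff}(X)^\vee}e^{-\langle y,-K_X\rangle}dy,\qquad \beta(X)=\#H^1(F,\Pic X_s),$$
where $dy$ gives covolume $1$ to $N$.

\subsubsection{The Batyrev--Manin--Peyre conjecture}
The following prediction is made for Fano varieties. It is customarily extended to equivariant compactifications, for which $-K_X$ is only big.

\begin{conj}\label{conj}
There is a thin subset $Z\subset X(F)$ such that
$$\lim_{s\to1^+}(s-1)^\rho\sum_{x\in X(F)\setminus Z}H(x)^{-s}=\alpha^*(X)\,\beta(X)\,\tau\bigl(\overline{X(F)}\bigr).$$
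\end{conj}

Following \cite{Pe3}, one can also prescribe all heights at once. Choose a basis of $\Pic X$, and adelic metrics on its members whose nonzero values at $v$ are powers of the cardinality $q_v$ of the residue field. Tensor products then give a metric on every line bundle. The logarithmic heights to the base $q$ form a map $h:X(F)\to N$, which we call a \textit{system of heights}.

\subsubsection{Main results}
For the rest of the paper we work in the following setting.

\begin{assump}\label{setting}
The group $G$ is smooth, connected and affine over $F$. It has a split unipotent normal subgroup $U$ such that $G/U$ is reductive. The variety $X$ is smooth and projective, it contains $G$ as a dense open subset, and the action of $G\times G$ by left and right translations extends to $X$.
\end{assump}

Let $D_\alpha$, $\alpha\in\cA$, be the irreducible components of $X\setminus G$. They are divisors, and they generate the effective cone. For $y\in N$, the notation $y\to\infty$ means that $\langle y,D_\alpha\rangle\to\infty$ for every $\alpha$.

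\begin{thm}\label{main}
Let $G$ and $X$ be as in Assumption \ref{setting}.
\begin{enumerate}
\item Fix a system of heights $h$ and an open and closed subset $W\subset X(\A)$. As $y\to\infty$,
$$\#\{x\in G(F)\cap W: h(x)=y\}=\bigl(c_W(y)+o(1)\bigr)\,q^{\langle y,-K_X\rangle}.$$
Here $c_W$ is periodic under a subgroup of finite index in $N$, and its mean value is
$$(\log q)^\rho\,\beta(X)\,\tau\bigl(W\cap\overline{X(F)}\bigr).$$
\item Conjecture \ref{conj} holds with $Z=X(F)\setminus G(F)$, for every adelic metric on $-K_X$.
\end{enumerate}
\end{thm}

\begin{rems}\leavevmode
\begin{enumerate}
\item The reductive group need not be split, and $G$ need not have a Levi subgroup. Every smooth connected affine group over $\F_q$ satisfies the assumption after base change to $F$. If $X$ also comes from $\F_q$, part (1) counts the morphisms $C\to X$ of a given class whose image meets $G$.
\item For $G=\Ga^n$, the theorem gives the leading term of \cite[Theorem 1.1]{Al} without the normal crossings hypothesis.
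\item The function $c_W$ need not be constant. For example, on the Weil restriction of $\mathbb{P}^1$ from $\F_{q^2}$ to $\F_q$, every morphism from $C$ has even degree with respect to $\cO(1,1)$.
\item We do not obtain a power-saving error term or a meromorphic continuation of the height zeta function. We also do not treat groups whose geometric unipotent radical is not defined and split over $F$.
\end{enumerate}
\end{rems}

\subsection{Rigid functions}
As in \cite{GMO}, we write the number of points as the integral of a matrix coefficient over a subset of $G(\A)$. When $U\ne1$, matrix coefficients need not decay, and we use an argument with no spectral gap in it.

A random point of $X(\A)$ meets $D_\alpha$ at some place of degree $n$ with probability of order $1/n$, for suitably divisible $n$. Since $\sum 1/n$ diverges, an automorphic function can contribute to the main term only if it barely distinguishes between two such points, for infinitely many $n$. We call such functions \textit{rigid} (Definition \ref{rigiddef}). We lift the problem to the group $\tG$ obtained by restricting a universal torsor of $X$ to $G$, and we show that rigid functions are then constant. Peyre's constant comes out of the lift, in the manner of \cite{Sa}.

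\subsection{Summary of the results on rigid functions}
Rigid functions are eliminated in three steps.
\begin{enumerate}
\item A rigid function which is invariant under $U(\A)$ is constant. This uses property (T), the Ramanujan conjecture for $\mathrm{GL}_2$ and the Chebotarev theorem.
\item There is no rigid character of order $p$. Such a character is given by the residues of a $1$-form on a Weil restriction along Frobenius. Rigidity forces the associated Brauer class to be unramified in codimension one, and purity for the Brauer group then applies.
\item A nonconstant rigid function has a Fourier coefficient, along some vector subquotient of $U$, which is a rigid character of order $p$.
\end{enumerate}

\begin{rem}
Step (3) uses the decomposition of automorphic functions according to the characters of a commutative normal subgroup and their orbits. This is the global form of Mackey theory in \cite[Section 3.2]{BKP} and \cite[Section 3.1]{Wo}. In step (2), the integration of symmetric multilinear forms adapts an argument for polynomials over finite fields \cite{TZ}, and the reduction of pole orders follows Kato's theory of Swan conductors \cite{Ka}. The idea of detecting ramification of a Brauer class by transversal local points goes back to Harari \cite{Hr}.
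\end{rem}

\subsection{Organization of the paper}
In Section \ref{setup}, we construct $\tG$ and compute the volumes that enter the main term.

In Section \ref{reduction}, we define rigid functions and reduce the count to their constancy.

Sections \ref{reductive}, \ref{wild} and \ref{unipotent} carry out the three steps above.

In Section \ref{final}, we deduce Theorem \ref{main}.

\section{Compactifications, heights and measures}\label{setup}
In this section, we describe the geometry of $X$ and compute the volume of the set of adelic points of a given multidegree.

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item The ring of integers of $F_v$ is $\cO_v$, its residue field is $\F_v$, and $\varpi$ is a uniformizer. Haar measures on $F_v$ give volume $1$ to $\cO_v$.
\item Degrees of places are taken over $\F_q$, also for finite extensions of $F$.
\item For an algebraic group $H$, the lattice of its characters over $F_s$ is $\widehat H$.
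\item The field $F_\alpha$ is the separable closure of $F$ in $F(D_\alpha)$. Its field of constants has degree $m_\alpha$ over $\F_q$.
\item The standard basis of $\Z^\cA$ is $(e_\alpha)$, and $\iota:N\to\Z^\cA$ is the map $y\mapsto(\langle y,D_\alpha\rangle)_\alpha$.
\end{itemize}
Torsors under a split unipotent group over an affine scheme are trivial. In particular $G\simeq U\times G/U$ as a variety, and $X_s$ is rational.

\subsection{The boundary}
\begin{lem}\label{boundary}\leavevmode
\begin{enumerate}
\item Each $D_\alpha$ is geometrically reduced.
\item The $D_\alpha$ span $\Pic X\otimes\mathbb{Q}$ and generate the effective cone. In particular, $\iota$ is injective.
\item A right invariant volume form $\omega_G$ has divisor $-\sum_\alpha\kappa_\alpha D_\alpha$, with all $\kappa_\alpha\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Div$ be the group of divisors on $X_s$ supported on the boundary. There is an exact sequence
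\begin{equation}\label{picseq}
0\to\widehat G\to\Div\to\Pic X_s\to\Pic G_s\to0.
\end{equation}
The group $\Pic G_s=\Pic (G/U)_s$ is finite. Since $X_s$ is smooth, projective and rational, $H^1(X,\cO_X)=0$ and $\Pic X_s$ is a lattice. The first, third and fourth terms of \eqref{picseq} do not change on passing to the algebraic closure. Hence neither does the second, which gives (1).

Since $\Pic G$ is finite, every divisor has a positive multiple equivalent to a divisor $A$ supported on the boundary. Suppose that $V=H^0(X,A)\subset F[G]$ is nonzero. It is stable under translations on both sides, so it contains the matrix coefficients of the representation of $G$ on $V$. The determinant of this representation is then a unit on $G$ lying in $H^0(X,(\dim V)A)$. Thus $(\dim V)A$ is equivalent to an effective boundary divisor, which gives (2).

Finally, $\omega_G^{-1}$ is a wedge product of vector fields on $X$ that are tangent to every $D_\alpha$. It therefore vanishes along $D_\alpha$.
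\end{proof}

\subsection{The universal torsor}
Let $S$ be the torus with $\widehat S=\Pic X_s$. Let $\pi:\cT\to X$ be the universal torsor that has a rational point over $1\in G(F)$. We put $\tG=\pi^{-1}(G)$ and $P=\prod_\alpha \mathrm{R}_{F_\alpha/F}\Gm$.

\begin{lem}\label{torsor}
The torsor $\tG\to G$ is a central extension by $S$. It has normal subgroups $U\subset G_1$ such that $\tG/U$ is reductive, $G_1/U$ is semisimple and simply connected, and $\tG/G_1=P$. The coordinate characters of $P_s$ extend to functions on $\cT_s$, whose divisors are the inverse images of the components of $X_s\setminus G_s$.
\end{lem}
\begin{proof}
Since $U$ is an affine space, the $S$-torsor $\tG$ is pulled back from a torsor $M\to G/U$. A torsor under a torus over a connected reductive group, with a rational point over $1$, is a central extension \cite[Th\'eor\`eme 5.6]{CT}. This makes $M$, and hence $\tG$, a group, with $\tG/U=M$.

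By \cite[Proposition 2.1.1]{CTS}, the variety $\cT_s$ has only constant units and has trivial Picard group. Hence $\Pic M_s=0$, so the derived group of $M$ is simply connected. It also follows that taking divisors identifies $\widehat M$ with $\Div=\widehat P$.
\end{proof}

Simply connected semisimple groups have trivial $H^1$ over $F$ and over $F_v$ \cite{Ha,BrT}. The same therefore holds for $G_1$ and $\tG$. So $\tG\to P$ is surjective on rational and on local points, and on adelic points by Lang's theorem. We set
$$\Gamma=\pi(\tG(F)),\qquad G^+=\pi(\tG(\A)),\qquad X^+=\pi(\cT(\A)).$$
For almost all $v$ we have $X(F_v)=\pi(\cT(\cO_v))$, by properness and Lang's theorem. Hence $X^+$ is open and closed in $X(\A)$, and $G^+=G(\A)\cap X^+$. The connecting map gives an isomorphism
\begin{equation}\label{cosets}
G(F)/\Gamma\simeq H^1(F,S).
\end{equation}
This group is finite. Indeed, its elements are locally trivial outside a fixed finite set of places, and the groups $H^1(F_v,S)$ and $\Sha(S)=\ker(H^1(F,S)\to\prod_vH^1(F_v,S))$ are finite.

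Taking degrees of ideles of the fields $F_\alpha$ gives a homomorphism $\deg:\tG(\A)\to\Z^\cA$, with kernel $\tG(\A)^1$. Its image is $\bigoplus_\alpha m_\alpha\Z$. Every value is attained on an element supported at finitely many places, which may be chosen outside any given finite set.

In the same way, the characters in $\Pic X$ give a homomorphism $\deg_S:S(\A)\to N$. Its image $\Lambda$ has finite index, and its kernel is $S(\A)^1=S(\A)\cap\tG(\A)^1$. We put
$$G^0=\pi\bigl(\tG(\A)^1\bigr).$$
This is an open normal subgroup of $G^+$ containing $\Gamma$.

\subsection{Local heights}\label{localheights}
Fix a system of heights, and let $s_\alpha$ be the canonical section of $\cO(D_\alpha)$. For $g\in G(\A)$, we define
$$\delta_v(g)=\bigl(-\log_{q_v}\|s_\alpha(g_v)\|_v\bigr)_\alpha\in\Z^\cA,\qquad \delta(g)=\sum_v\deg(v)\,\delta_v(g).$$
Then $\delta=\iota\circ h$ on $G(F)$. After scaling $\omega_G$, we have $|\omega_G|_v=q_v^{\kappa\cdot\delta_v}\tau_v$.

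Choose $n_0$ such that all our data extend to good models away from the places of degree less than $n_0$. For $\deg v\geq n_0$, the vector $\delta_v(g)$ consists of the intersection multiplicities of $g_v$ with the $D_\alpha$, and it is bi-invariant under $G(\cO_v)$. At every place, $\delta_v$ is bounded below. Moreover, $\delta_v(kxk')-\delta_v(x)$ extends to a locally constant function on $G(F_v)^2\times X(F_v)$, because the $D_\alpha$ are invariant. Thus $\delta$ is bi-invariant under a compact open subgroup of $G(\A)$.

\begin{lem}\label{langweil}
Let $\deg v\geq n_0$.
\begin{enumerate}
\item The set $\{\delta_v=0\}$ has $\tau_v$-measure $L_v(1,\widehat G)^{-1}+O(q_v^{-2})$.
\item The set $\{\delta_v=e_\alpha\}$ is a disjoint union of sets $\Omega_w$, indexed by the places $w\mid v$ of $F_\alpha$ with $F_{\alpha,w}=F_v$. Each has measure $q_v^{-1}+O(q_v^{-3/2})$.
\item The remaining points of $X(F_v)$ have measure $O(q_v^{-2})$.
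\end{enumerate}
\end{lem}
\begin{proof}
Each residue disc has measure $q_v^{-\dim X}$. Part (1) follows from Steinberg's formula for $\#G(\F_v)$. The singular locus of the boundary has codimension at least two in $X$ by Lemma \ref{boundary}(1), so the discs over it have total measure $O(q_v^{-2})$. In a disc over a smooth point of the boundary, a proportion $1-q_v^{-1}$ of the points meet the boundary transversally. The places $w$ in (2) index the geometric components of $D_\alpha$ modulo $v$ that are defined over $\F_v$, and the Lang--Weil estimate finishes the proof.
\end{proof}

A point $x\in\cT(F_v)$ gives a basis vector in the fiber at $\pi(x)$ of every line bundle on $X$. Applying $-\log_{q_v}\|\cdot\|_v$ to these vectors defines $\nu_v(x)\in N$. This vanishes on $\cT(\cO_v)$ for $\deg v\ge n_0$. The map $\nu=\sum_v\deg(v)\nu_v:\cT(\A)\to N$ satisfies
\begin{equation}\label{nu}
\nu(sx)=\nu(x)-\deg_S(s),\qquad \delta(\pi g)=\deg(g)+\iota\nu(g)
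\end{equation}
for $s\in S(\A)$ and $g\in\tG(\A)$. The second identity holds because $s_\alpha$, viewed as a function on $\tG$, is a constant times the norm of the $\alpha$-component of $\tG\to P$. In particular, $\nu$ induces a locally constant map $\bar\nu:X^+\to N/\Lambda$.

\subsection{Volumes}
For $H=S,\tG,G$, we equip $H(\A)$ with the right Haar measure
$$q^{(1-g_C)\dim H}L^*(\widehat H)^{-1}\prod_vL_v(1,\widehat H)|\omega_H|_v.$$
By \eqref{picseq} we have $L_v(s,\widehat P)=L_v(s,\widehat G)L_v(s,\widehat S)$. So the measure on $G^+$ is the quotient of the other two. Put $b=(\log q)^{\#\cA}\prod_\alpha m_\alpha$.

The quotient $P(F)\backslash P(\A)^1$ has volume $b$ by the class number formula. The groups $U$ and $G_1/U$ have Tamagawa number $1$, the latter by Weil's conjecture \cite{GL}. The filtration of Lemma \ref{torsor} is exact on rational and adelic points, so $\tG(F)\backslash\tG(\A)^1$ has volume $b$. By Ono's formula, in the form proved by Oesterl\'e \cite[IV.3]{Oe}, the quotient $S(F)\backslash S(\A)^1$ has volume $(\log q)^\rho[N:\Lambda]\beta(X)/\#\Sha(S)$. Therefore
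\begin{equation}\label{covolume}
\vol(\Gamma\backslash G^0)=\frac{b\cdot\#\Sha(S)}{(\log q)^\rho\,[N:\Lambda]\,\beta(X)}.
\end{equation}

For an open and closed subset $W\subset X^+$ and for $y\in N$, let
$$W_y=\{x\in W:\bar\nu(x)=y+\Lambda\},\qquad B(W,y)=\{g\in G(\A)\cap W_y:\delta(g)=\iota y\}.$$
By \eqref{nu}, an element $g\in G^+$ with $\delta(g)=\iota y$ lies in $G^0$ if and only if $\bar\nu(g)=y+\Lambda$. Hence
\begin{equation}\label{ball}
B(W,y)\subset G^0,\qquad \Gamma\cap B(W,y)=\{\gamma\in\Gamma\cap W:h(\gamma)=y\}.
\end{equation}

\begin{prop}\label{volume}
The quantity $q^{-\langle y,-K_X\rangle}\vol B(W,y)$ is bounded on $N$. It equals $b\,\tau(W_y)+o(1)$ as $y\to\infty$.
\end{prop}
\begin{proof}
Fix the class of $y$ modulo $\Lambda$. By additivity, we may assume that $W=W_y$ is a product $\prod_vW_v$. Let $Z_{\alpha,v}(z)=\prod_{w\mid v}(1-(z/q)^{\deg w})^{-1}$, where $w$ runs over places of $F_\alpha$, and let $Z_\alpha=\prod_vZ_{\alpha,v}$. In the variables $z=(z_\alpha)$, we have
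$$\sum_{e\in\Z^\cA}\vol\{g\in G(\A)\cap W:\delta(g)=e\}\,q^{-\kappa\cdot e}z^e=\Phi(z)\prod_\alpha Z_\alpha(z_\alpha),$$
where
$$\Phi(z)=\frac{q^{(1-g_C)\dim X}}{L^*(\widehat G)}\prod_v\Bigl(L_v(1,\widehat G)\prod_\alpha Z_{\alpha,v}(z_\alpha)^{-1}\int_{W_v}z^{\deg(v)\delta_v}\,d\tau_v\Bigr).$$
By Lemma \ref{langweil}, the factor at $v$ is $1+O(q_v^{-3/2})$ for the $\ell^1$-norm on coefficients. So the coefficients of $\Phi$ are absolutely summable, and $\Phi(1)=\tau(W)/L^*(\widehat P)$. By \eqref{nu}, they are supported on $\iota y+\bigoplus_\alpha m_\alpha\Z$.

The coefficients of $Z_\alpha$ are bounded. Along the multiples of $m_\alpha$, they tend to $m_\alpha\log q$ times the residue of $\zeta_{F_\alpha}$ at $s=1$. The product of these residues is $L^*(\widehat P)$, and the proposition follows by dominated convergence.
\end{proof}

\section{Rigid functions and the counting problem}\label{reduction}
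In this section, we introduce rigid functions and show that they are the only obstruction to comparing $\#(\Gamma\cap B(W,y))$ with a volume. We write $R$ for the unitary action of $G^+$ on $\cH=L^2(\Gamma\backslash G^+)$ by right translation. We view $L^2(\Gamma\backslash G^0)$ as a subspace of $\cH$. A function is \textit{smooth} if it is fixed by a compact open subgroup.

\subsection{Random points of a given degree}\label{random}
For $n\geq n_0$, let $G_n=\prod_{\deg v=n}G(F_v)$ and $K_n=\prod_{\deg v=n}G(\cO_v)$. Give $G_n$ the probability measure proportional to $\prod\tau_v$, and consider the random vector $\delta_{[n]}=\sum_{\deg v=n}\delta_v$. Conditioning on $\delta_{[n]}=e$ gives the normalized Haar measure on a $K_n$-bi-invariant set. For $e=e_\alpha$, we call this measure $\mu_{n,\alpha}$.

Let $n\to\infty$ through multiples of $m_\alpha$. By Lemma \ref{langweil} and the prime number theorem for $F_\alpha$,
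\begin{equation}\label{harmonic}
\Pr(\delta_{[n]}=e_\alpha)\sim m_\alpha/n.
\end{equation}
A $\mu_{n,\alpha}$-random point is integral except at one place, where it lies in some $\Omega_w$. The place $w$ is asymptotically uniform among the places of degree $n$ of $F_\alpha$.

Such a point $g$ has a lift $\tilde g\in\prod_{\deg v=n}\cT(\cO_v)$, which we call an \textit{integral lift}. By Lemma \ref{torsor}, the image of $\tilde g$ in $P(\A)$ is a uniformizer at $w$ and a unit elsewhere. Thus $\deg\tilde g=ne_\alpha$, and $g^{-1}g'\in G^0$ for any two such points $g,g'$.

\begin{defn}\label{rigiddef}
Fix a sequence of positive integers $n_j$ with $j!\mid n_j$. A function $\psi\in\cH$ is \textit{rigid} if, for every $\alpha$,
$$\lim_{j\to\infty}\iint\|R(g^{-1}g')\psi-\psi\|^2\,d\mu_{n_j,\alpha}(g)\,d\mu_{n_j,\alpha}(g')=0.$$
We denote by $\cR$ the space of rigid functions in $L^2(\Gamma\backslash G^0)$.
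\end{defn}

\begin{lem}\label{closure}
Rigid functions form a closed $G^+$-invariant subspace of $\cH$, stable under restriction to $\Gamma\backslash G^0$. The bounded smooth elements of $\cR$ are dense in $\cR$, and they are stable under products and complex conjugation.
\end{lem}
\begin{proof}
Let $x\in G^+$. For large $n$, its component $x_n$ in $G_n$ lies in $K_n$, and $x^{-1}g^{-1}g'x=(gx_n)^{-1}(g'x_n)$. This proves invariance. Closedness holds because $R$ is unitary, and stability under restriction holds because $g^{-1}g'\in G^0$. Finally, a Lipschitz function of finitely many elements of $\cR$ lies in $\cR$. This gives truncations, conjugates and products of bounded functions, and we obtain smooth functions by averaging over compact open subgroups.
\end{proof}

Being closed and $G^0$-invariant, $\cR$ is preserved by the orthogonal projection onto any eigenspace of a subgroup of $G^0$. Sections \ref{reductive}--\ref{unipotent} are devoted to the following statement.

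\begin{thm}\label{rigidity}
For every choice of $(n_j)$, the space $\cR$ consists of the constants.
\end{thm}

\subsection{Counting by matrix coefficients}
\begin{prop}\label{counting}
Assume Theorem \ref{rigidity}, and let $W\subset X^+$ be open and closed. Then $q^{-\langle y,-K_X\rangle}\#(\Gamma\cap B(W,y))$ is bounded on $N$. As $y\to\infty$, it equals
$$\frac{b\,\tau(W_y)}{\vol(\Gamma\backslash G^0)}+o(1).$$
\end{prop}
\begin{proof}
Fix the class of $y$ modulo $\Lambda$. We may assume that $W_y\neq\emptyset$, and that $W_y$ imposes no condition at places of degree at least $n_0$. Choose a compact open subgroup $K\subset G^0$, with $\Gamma\cap K=1$, under which $W_y$ and $\delta$ are bi-invariant. Let $\phi$ be the characteristic function of $\Gamma K$, and write $B=B(W,y)$. Unfolding gives
$$\int_B\langle R(g)\phi,\phi\rangle\,dg=\vol(K)^2\,\#(\Gamma\cap B).$$
Together with Proposition \ref{volume}, this proves boundedness.

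Let $\cH_0\subset\cH$ consist of the functions that are constant on the cosets of $G^0$, and let $\cH_1$ be its orthogonal complement. Both are invariant. Write $\phi=\phi_0+\phi_1$ accordingly. Since $B\subset G^0$, the contribution of $\phi_0$ to the integral is $\vol(K)^2\vol(B)/\vol(\Gamma\backslash G^0)$. It remains to prove that
$$I(y)=\frac1{\vol B}\int_B\langle R(g)\phi_1,\phi_1\rangle\,dg$$
tends to zero.

Let $A_{n,e}$ be the average of $R(g)$ over $\{g\in G_n:\delta_{[n]}=e\}$, and put
$$Q_n=\sum_e\Pr(\delta_{[n]}=e)\,A_{n,e}^*A_{n,e}.$$
Then $0\le Q_n\le1$, and operators attached to different $n$ commute. Fix $r\geq n_0$. The part of $B$ on which $\delta_{[n_0]},\dots,\delta_{[r]}$ have given values is a product of the corresponding subsets of $G_{n_0},\dots,G_r$ with a set supported at the other places. By Proposition \ref{volume}, its relative volume in $B$ tends to the product of the probabilities of these values. Hence
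\begin{equation}\label{limsup}
\limsup_{y\to\infty}|I(y)|\le\|\phi_1\|\;\E\Bigl\|\prod_{n=n_0}^rA_{n,\delta_{[n]}}\phi_1\Bigr\|\le\|\phi_1\|\,\Bigl\langle\prod_{n=n_0}^rQ_n\phi_1,\phi_1\Bigr\rangle^{1/2}.
\end{equation}

We claim that the strong limit $Q=\prod_{n\geq n_0}Q_n$ vanishes on $\cH_1$. Otherwise, for some $\epsilon>0$, there is a unit vector $\psi\in\cH_1$ in the spectral subspace where $Q\geq\epsilon$. On this subspace $\sum_n(1-Q_n)\le-\log\epsilon$. By \eqref{harmonic}, for every common multiple $m$ of the $m_\alpha$,
$$\sum_{m\mid n,\ n\gg0}\frac1n\sum_\alpha\bigl(1-\|A_{n,e_\alpha}\psi\|^2\bigr)<\infty.$$
The harmonic series diverges, so the inner sum tends to zero along some sequence $n_j$ with $j!\mid n_j$. The double integral in Definition \ref{rigiddef} equals $2(1-\|A_{n_j,e_\alpha}\psi\|^2)$, so $\psi$ is rigid. By Lemma \ref{closure} and Theorem \ref{rigidity}, every translate of $\psi$ is constant on $\Gamma\backslash G^0$. Thus $\psi\in\cH_0$, a contradiction.

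Letting $r\to\infty$ in \eqref{limsup} completes the proof.
\end{proof}

\section{The reductive quotient}\label{reductive}
In this section, we prove that a function in $\cR$ which is invariant under $U(\A)$ is constant. We regard elements of $\cR$ as functions on $\tG(F)\backslash\tG(\A)^1$.

\subsection{The torus}
\begin{prop}\label{toric}
A function in $\cR$ which is invariant under $G_1(\A)$ is constant.
\end{prop}
\begin{proof}
These functions form a closed invariant subspace of $L^2(P(F)\backslash P(\A)^1)$, so they are spanned by characters. Let $\chi=\prod_\alpha\chi_\alpha$ be a rigid character. Here $\chi_\alpha$ factors through the degree zero part of a ray class group of $F_\alpha$. If the random points $g,g'$ correspond to the places $w,w'$ of $F_\alpha$, then $\chi(g^{-1}g')=\chi_\alpha(w'-w)$. By the Chebotarev theorem, $w'-w$ becomes equidistributed in this finite group. Rigidity therefore gives $\chi_\alpha=1$.
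\end{proof}

\subsection{The simply connected factors}
We use the following three results.
\begin{enumerate}
\item[(a)] If $H'$ is simply connected and absolutely almost simple over a global function field $E$, and is isotropic at $w$, then $H'(E)H'(E_w)$ is dense in $H'(\A_E)$ \cite{Pr}.
\item[(b)] For a reduced irreducible root system of rank at least two, the Steinberg group over a finitely generated commutative ring has property (T) \cite[Theorem 1.1]{EJK}.
\item[(c)] If $H'$ is a form of $\mathrm{SL}_2$ that splits at $w$, then $H'(E_w)$ acts by a tempered representation on the orthogonal complement of the constants in $L^2(H'(E)\backslash H'(\A_E))$. This is the Ramanujan conjecture \cite{Dr}, combined with the Jacquet--Langlands correspondence \cite{JL} and the theory of Eisenstein series.
\end{enumerate}

\begin{prop}\label{semisimple}
A function in $\cR$ which is invariant under $U(\A)$ is constant.
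\end{prop}
\begin{proof}
Let $H=\mathrm{R}_{E/F}H'$ be an $F$-simple factor of $G_1/U$, with $H'$ absolutely almost simple. It is normal in $\tG/U$. By Proposition \ref{toric}, it suffices to rule out a smooth $U(\A)$-invariant unit vector $\psi\in\cR$ orthogonal to all $H(\A)$-invariant functions. By (a), such a $\psi$ is also orthogonal to the $H'(E_w)$-invariant functions whenever $H'$ splits at $w$.

Pull back a nonconstant regular function along the surjection $G\to H^{\mathrm{ad}}$. Since $X$ is projective, it has a pole along some $D_\alpha$. Fix $\epsilon>0$, take $j$ large, and let $g$ be $\mu_{n_j,\alpha}$-random, with nonintegral component at $v$. By the Chebotarev theorem, with probability bounded away from zero, $v$ splits completely in a fixed splitting field of $H$. With probability tending to one, the image of $g_v$ lies outside $H^{\mathrm{ad}}(\cO_v)$ and $\|R(g)\psi-A_{n_j,e_\alpha}\psi\|\le\epsilon$. Choose $g$ with these three properties.

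The vector $A_{n_j,e_\alpha}\psi$ is fixed by $H(\cO_v)$. So every element of $g^{-1}H(\cO_v)g$ moves $\psi$ by at most $2\epsilon$. Choose a place $w\mid v$ of $E$ at which the image of $g$ is not integral, and put $K'=H'(\cO_w)$. This group fixes $\psi$.

By the Cartan decomposition, we can choose a pinning over $\cO_w$ such that $g^{-1}K'g=\lambda(\varpi)^{-1}K'\lambda(\varpi)$, with $\lambda$ a nonzero dominant coweight. If $\theta$ is the highest root, this group contains the root element $x_\theta(\varpi^{-1})$. The element $a=\theta^\vee(\varpi)$ lies in $K'x_\theta(\varpi^{-1})K'$. Hence
\begin{equation}\label{almost}
\|R(a)\psi-\psi\|\le2\epsilon.
\end{equation}

If $H'$ has absolute rank one, then by (c) the coefficient $\langle R(a)\psi,\psi\rangle$ is bounded by the Harish-Chandra function at $a$. This is $O(q_w^{-1})$, contradicting \eqref{almost}.

Otherwise, map $\Z[x_1,x_2,x_3]$ to $E_w$ by sending the variables to $\varpi$, $\varpi^{-1}$ and a generator of $\F_w$. The Steinberg group over this ring has dense image in $H'(E_w)$. Fix a finite Kazhdan set for it, using (b). Its elements map to products of boundedly many root elements, whose parameters have poles of bounded order. The bounds do not depend on $w$.

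Every root pairs nontrivially with some Weyl conjugate of $\theta^\vee$. So these elements are words of bounded length in $K'$ and $a^{\pm1}$. For small $\epsilon$, \eqref{almost} then produces a nonzero $H'(E_w)$-invariant vector in the representation generated by $\psi$. This is again a contradiction.
\end{proof}

\section{Characters of order $p$}\label{wild}
In this section, we show that $\cR$ contains no character of order $p$. In Section \ref{residues}, we express the automorphic characters of $U$ by residues. In Section \ref{puritysec}, we give a criterion for residues to vanish, and in Section \ref{rigidchar} we combine the two.

We write characters of order $p$ additively, with values in $\F_p$, and we put $\res_v=\Tr_{\F_v/\F_p}\circ\Res_v$. Fix $t\in F\setminus F^p$. The Cartier operator $\mathcal{C}$ satisfies $\res_v(f^p\omega)=\res_v(f\,\mathcal{C}\omega)$.

\begin{exmp}\label{exotic}
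Consider the split unipotent group with multiplication
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+(xy')^p).$$
Since $\mathcal{C}(dt)=0$, the sum $\sum_v\res_v(z_v\,dt)$ is an automorphic character. It is nontrivial on the adelic points of the derived group.
\end{exmp}

\subsection{Residue functions}\label{residues}
For $m\geq0$, every $x\in F_v$ is uniquely of the form $\sum_{0\le a<p^m}t^a\lambda_a(x)^{p^m}$. The maps $\lambda_a$ are additive and preserve $F$. We call the $\lambda_a(x)$ the \textit{components} of $x$ of level $m$.

\begin{defn}
A family of functions $f_v:F_v^k\to\F_p$, indexed by all places, is a \textit{residue function} if $f_v(x)=\res_v\Theta(x)$ for some $\Theta$ independent of $v$. Here $\Theta$ is a polynomial, with coefficients in $\Omega^1_F$, in the components of some level of $x_1,\dots,x_k$.
\end{defn}

Residue functions are stable under sums and under polynomial substitutions with coefficients in $F$. They vanish on $\cO_v^k$ for almost all $v$, and $\sum_vf_v$ vanishes on $F^k$ by the residue theorem.

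Call $\Theta$ \textit{reduced} if none of its monomials is a $p$-th power. By means of the Cartier operator, every residue function that vanishes at the origin can be represented by a reduced polynomial.

\begin{lem}\label{unique}
A reduced polynomial representing the zero function is zero.
\end{lem}
\begin{proof}
The components are independent variables in $F_v$. Suppose that $\Theta\neq0$. On some open cone of positive weights, a single monomial of $\Theta$ has the largest weight. This monomial is not a $p$-th power, so the cone contains integral weights for which its weight $n$ is prime to $p$.

Substitute the corresponding powers of one variable $y$. We get a polynomial with leading term $y^n\omega$. For $y$ with a pole of large order, Hensel's lemma shows that this polynomial maps $y(1+\varpi\cO_v)$ onto $(1+\varpi\cO_v)y^n\omega$. The function $\res_v$ is not constant on the latter set.
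\end{proof}

\begin{lem}\label{symmetrize}
Let $B(x_1,\dots,x_r)$ be a symmetric multiadditive residue function which vanishes whenever $p$ of its arguments are equal. Then there is a multiadditive residue function $B'$ such that
$$B(x_1,\dots,x_r)=\sum_{\sigma\in \mathfrak{S}_r}B'(x_{\sigma(1)},\dots,x_{\sigma(r)}).$$
\end{lem}
\begin{proof}
Represent $B$ by a reduced polynomial $\Theta$. Substituting a sum of two variables for one variable preserves reducedness. So Lemma \ref{unique} shows that $\Theta$ is itself symmetric and multiadditive. Its terms are therefore of the form $\omega\,\ell_1(x_1)\cdots\ell_r(x_r)$, where each $\ell_i$ is one of the symbols $\lambda_a^{p^k}$.

If no symbol occurs $p$ or more times in a term, its stabilizer in $\mathfrak{S}_r$ has order prime to $p$. The sum over its orbit then has the required form. This proves the lemma if $r<p$. For $r\geq p$, it suffices to rewrite the other terms, allowing new additive symbols, so that no such repetition occurs.

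Set $x_1=\dots=x_p=x$. The terms that are not fixed by the cyclic permutation of these variables cancel in groups of $p$. There remains
$$\sum_{\ell,J}\omega_{\ell,J}\,\ell(x)^pJ(x_{p+1},\dots,x_r),$$
where $\omega_{\ell,J}$ is the coefficient of $\ell(x_1)\cdots\ell(x_p)J$ in $\Theta$. This polynomial represents zero. Since $\Theta$ is reduced, none of the monomials $\ell^pJ$ occurring here is a $p^k$-th power of another. By Lemma \ref{unique}, each term therefore represents zero by itself.

Suppose that $\omega_{\ell,J}\neq0$. Then $J$ must be a $p$-th power, and so $\ell$ is not. Consequently $\ell$ occurs exactly $p$ times in this term, and no other symbol occurs $p$ times. Since $\ell(x)$ takes all values, we also get
\begin{equation}\label{exact}
\res_v(f^p\omega_{\ell,J})=0\qquad\text{for all }f\in F_v.
\end{equation}

Now write $\ell=\sum_{i=0}^{p-1}t^i\ell_i'$, where $\ell'_i(x)$ is the $p$-th power of a component of level one of $\ell(x)$. Expand $\ell(x_1)\cdots\ell(x_p)$ in the new symbols $\ell_i'$. By \eqref{exact}, the terms in which all $p$ indices are equal represent zero, and we delete them. Doing this for every term with a $p$-fold symbol gives a symmetric expression of the desired kind.
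\end{proof}

\begin{prop}\label{algebraic}
Let $\chi:U(\A)\to\F_p$ be a continuous homomorphism which is trivial on $U(F)$. In affine coordinates on $U$, the family $(\chi_v)$ is a residue function.
\end{prop}
\begin{proof}
We use induction on $\dim U$. Choose a split normal subgroup $U'$ with quotient $\Ga$, and a section $s:\Ga\to U$ of varieties with $s(0)=1$. It suffices to treat $f_v(x)=\chi_v(s(x))$. This family has the following properties:
\begin{itemize}
\item The $f_v$ are continuous, vanish at $0$, and vanish on $\cO_v$ for almost all $v$.
\item The sum $\sum_vf_v$ vanishes on $F$.
\item The family $f_v(x+y)-f_v(x)-f_v(y)$ is a residue function, by the result for $U'$.
\end{itemize}
We show that any family with these properties is a residue function.

Let $\Delta_y$ be the difference operator with step $y$. By the third property, there is an $r$ such that all differences of order $r+1$ of all $f_v$ vanish. We use induction on $r$. If $r\le1$, then $\sum_vf_v$ is a character of $\A/F$. So $f_v(x)=\res_v(x\omega)$ for some $\omega\in\Omega_F^1$.

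If $r\geq2$, then $B=\Delta_{x_1}\cdots\Delta_{x_r}f$ is a symmetric multiadditive residue function. On $\F_p$-valued functions we have $\Delta_x^p=\Delta_{px}=0$, so Lemma \ref{symmetrize} applies. The residue function $B'(x,\dots,x)$ has the same differences of order $r$ as $f$. Subtracting it preserves the three properties and lowers $r$.
\end{proof}

\subsection{Transversal points and purity}\label{puritysec}
Let $\cW$ be a smooth scheme of finite type over an open subset of $C$, of relative dimension $s$. We give $\cW(\cO_v)$ the measure for which each class modulo $\varpi^k$ has mass $q_v^{-ks}$. We put $\cW(n)=\bigsqcup_{\deg v=n}\cW(\cO_v)$. For a rational $1$-form $\xi$ on the $\F_q$-variety $\cW$, let $\xi[x]=\res_v(x^*\xi)$. This is defined for almost every $x\in\cW(\cO_v)$.

We recall three facts about Brauer groups.
\begin{itemize}
\item For a field $K$ of characteristic $p$, sending $a\,db/b$ to the Artin--Schreier cyclic algebra $[a,b)$ defines a homomorphism $\Omega^1_K\to\Br K$. It kills exact forms and the forms $\mathcal{C}^{-1}\omega-\omega$ \cite[Theorem 9.2.4]{GS}.
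\item For $K=F_v$, the invariant of the class of $\omega$ is $\frac1p\res_v\omega$ \cite[XIV, \S5]{Se}.
\item The Brauer group of a regular integral noetherian scheme is the intersection of the Brauer groups of its local rings in codimension one \cite[Theorem 1.2]{Ce}.
\end{itemize}

\begin{prop}\label{purity}
Suppose that, for each prime divisor $\cE\subset\cW$ dominating $C$, there are constants $c_j\in\F_p$ such that
$$\{x\in\cW(n_j): x\text{ reduces to a point of }\cE,\ \xi[x]\neq c_j\}$$
has measure $o(1/n_j)$. Then there is an integer $M\geq1$ such that $\xi[x]=0$ almost everywhere on $\cW(\cO_v)$, for all but finitely many $v$ with $M\mid\deg v$.
\end{prop}
\begin{proof}
Fix a geometric component of such a divisor $\cE$. Near its generic point, choose \'etale coordinates $u,x_1,\dots,x_s$ in which it is given by $u=0$. The completed function field is $k((u))$, where $k$ is the function field of the component over $\overline\F_q$. For some $r\geq1$, we can write
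$$\xi=\sum_{m\le r}\xi_m,\qquad \xi_m=u^{-m}\Bigl(\omega_m+a_m\frac{du}u\Bigr),\qquad\omega_m\in\Omega^1_k,\quad a_m\in k.$$

A transversal arc has a unique parametrization of the form $x_i=\sum_{l\ge0}x_{i,l}u^l$. The residue of $\xi$ along it is a polynomial $\sigma\in k[x_{i,l}:l\geq1]$. If $x_{i,l}$ is given weight $l$, then the contribution $\sigma_m$ of $\xi_m$ is homogeneous of weight $m$.

\textit{Step 1: the polynomial $\sigma$ has the form $f^p-f$.} Let $J$ be the variety of $r$-jets of transversal arcs, centered in a small open subset of our component and \'etale over $C$. It is nonempty because $\cW$ is smooth over $C$. It is geometrically irreducible of dimension $s(r+1)$, and $\sigma$ is a regular function on it.

Let $n=n_j$ with $j$ large, so that $J$ is defined over $\F_{q^n}$. All but a proportion $o(1)$ of the points of $J(\F_{q^n})$ lie over places of degree exactly $n$. Each of them determines a class modulo $\varpi^{r+1}$ in $\cW(n)$. This class has measure $q^{-ns(r+1)}$, it arises from at most $n$ points, and on it $\xi[x]=\Tr\sigma$.

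By the hypothesis, $\Tr\sigma$ is therefore constant on a proportion $1-o(1)$ of $J(\F_{q^n})$. By the Lang--Weil estimate, the cover $f^p-f=\sigma$ of $J$ cannot be geometrically irreducible. So it splits. The function $f$ is a polynomial over $k$, because polynomial rings are integrally closed.

\textit{Step 2: the Brauer class of $\xi$ comes from $k[[u]]$.} We modify $\xi$ by exact forms and by forms $\mathcal{C}^{-1}\omega-\omega$. This changes neither its class nor the conclusion of Step 1.

Let $\xi_m$ be the leading term, and suppose that $m\geq1$. Then $\sigma_m$ is either zero or the part of highest weight of $f^p-f$. In both cases it is a $p$-th power, so its partial derivatives vanish. We have
$$d\xi_m=u^{-m}\Bigl(d\omega_m+\vartheta\wedge\frac{du}u\Bigr),\qquad\vartheta=da_m+m\omega_m.$$
Write $\partial_i=\partial/\partial x_i$. By Cartan's formula, $\partial\sigma_m/\partial x_{i,l}$ is the residue along the arc of the contraction of $d\xi_m$ with $u^l\partial_i$.

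For $l=m$, this residue is $\vartheta(\partial_i)$, so $\vartheta=0$. For $l=m-1$, it is then $\sum_{i'}d\omega_m(\partial_i,\partial_{i'})x_{i',1}$, so $d\omega_m=0$. If $p\nmid m$, it follows that $\xi_m=d(-a_mu^{-m}/m)$. If $p\mid m$, then $da_m=0$, and modulo exact forms
$$\xi_m=\mathcal{C}^{-1}\Bigl(u^{-m/p}\Bigl(\mathcal{C}\omega_m+a_m^{1/p}\frac{du}u\Bigr)\Bigr).$$
In either case we can lower $m$.

Once all terms with $m\geq1$ are gone, we have $\sigma=a_0=f^p-f$ with $f\in k$. So $a_0\,du/u$ can be removed as well. What remains is a regular form. It is a sum of forms $a\,db/b$ with $a\in k[[u]]$ and $b\in k[[u]]^\times$, and these give Azumaya algebras.

\textit{Step 3: conclusion.} A central simple algebra has an Azumaya order over a discrete valuation ring if it has one over the completion. By Step 2 and purity, the class of $\xi$ extends over the generic fiber of $\cW\otimes\overline\F_q\to C\otimes\overline\F_q$. After removing finitely many points of $C$, it thus extends over $\cW\otimes\F_{q^M}$ for some $M$. If $M\mid\deg v$, every point of $\cW(\cO_v)$ lifts to this scheme. The proposition follows because $\Br\cO_v=0$.
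\end{proof}

\subsection{Rigid characters}\label{rigidchar}
\begin{prop}\label{nochar}
The space $\cR$ contains no character of $G^0$ of order $p$.
\end{prop}
\begin{proof}
View a rigid character of order dividing $p$ as a homomorphism $\chi:\tG(\A)^1\to\F_p$, trivial on $\tG(F)S(\A)^1$. We show that $\chi=0$.

\textit{Step 1: extension to $\tG(\A)$.} Any two elements of $\tG(F_v)$ can be completed to elements of $\tG(\A)^1$ whose other nontrivial components lie at disjoint sets of places. So $\chi$ kills all local commutators. By continuity, it kills the commutator subgroup of $\tG(\A)$. As $\tG(\A)/\tG(\A)^1$ is free abelian, $\chi$ extends to a homomorphism $\sum_v\chi_v:\tG(\A)\to\F_p$.

For almost all $v$, the character $\chi_v$ vanishes on $\tG(\cO_v)$. Rigidity says that $\chi(\tilde g)$ takes a single value $c_{j,\alpha}$ with $\mu_{n_j,\alpha}$-probability tending to one. By \eqref{harmonic} and Lemma \ref{langweil}(3), it follows that
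\begin{equation}\label{constant}
\{x\in\cT(n_j):\pi(x)\text{ reduces to a point of }D_\alpha,\ \chi_v(x)\neq c_{j,\alpha}\}
\end{equation}
has measure $o(1/n_j)$.

\textit{Step 2: a formula for $\chi_v$.} Let $T$ be a maximal $F$-torus of $\tG$, split by a finite Galois extension $E/F$. Over $E$, an element of the big cell of $\tG/U$ is a product of root elements and an element of $T$. Root elements are commutators, since
$$x_\gamma(y)=\bigl[\gamma^\vee(c),\,x_\gamma\bigl(y/(c^2-1)\bigr)\bigr]$$
for a fixed $c\in E^\times$ with $c^2\neq1$. Lift these commutators to $\tG$ by a section of varieties. We obtain rational maps $f_U:\tG_E\dashrightarrow U_E$ and $f_T:\tG_E\dashrightarrow T_E$. For every $F$-embedding $E\to F_v$, they satisfy
$$\chi_v(g)=\chi_v(f_U(g))+\chi_v(f_T(g))$$
for all $g\in\tG(F_v)$ over the big cell.

The first term is described by Proposition \ref{algebraic}. For the second, compose $\chi$ with the norm $T(\A_E)\to T(\A)$. This gives an automorphic character of a split torus, whose component at the chosen place of $E$ is $\chi_v$. By class field theory and \cite[XIV, \S5]{Se}, there are $a_i\in E$, independent of the place, such that $\chi_v(z)=\sum_i\res_v(a_i\,dz_i/z_i)$ in split coordinates $z_i$.

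\textit{Step 3: passage to a Weil restriction.} Let $C^\circ\subset C$ be a small open subset, and let $C'\to C^\circ$ be the \'etale cover with function field $E$. Put $\cY=\cT\times_{C^\circ}C'$. A point of $\cY(\cO_v)$ is a point of $\cT(\cO_v)$ together with an embedding $E\to F_v$.

Let $m$ be the level in Proposition \ref{algebraic}. Let $\cW$ be the Weil restriction of $\cY$ along the $m$-th power of the absolute Frobenius of $C^\circ$. It is smooth over $C^\circ$ \cite[7.6]{BLR}. Relative Frobenius gives a morphism $\cW\to\cY$. In \'etale coordinates on $\cY$, this is the base change of the map $(x_a)\mapsto\sum_at^ax_a^{p^m}$, applied to each coordinate. Hence $\cW(\cO_v)\to\cY(\cO_v)$ is a measure preserving bijection.

The components of a rational function on $\cY$ are rational functions on $\cW$. So Step 2 gives a rational $1$-form $\xi$ on $\cW$ such that $\xi[x]=\chi_v(x)$ almost everywhere.

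\textit{Step 4: conclusion.} Let $\cE\subset\cW$ be a prime divisor dominating $C$. If $\cE$ lies over some $D_\alpha$, then \eqref{constant} gives the hypothesis of Proposition \ref{purity}. Otherwise its generic point lies over $G$. In that case the points of $\cW(n)$ reducing to $\cE$ map into $\tG(\cO_v)$, apart from a set of measure $O(q^{-n})$. The hypothesis then holds with $c_j=0$.

Let $M$ be as in Proposition \ref{purity}. Choose a place $v$ of large degree which splits completely in $E$, with $\deg v$ divisible by $M$ and by $p[N:\Lambda]$. Then $\chi_v$ vanishes on $\cT(\cO_v)\cap\tG(F_v)$, by continuity. It also vanishes on $S(F_v)$. Indeed, the restriction of $\chi$ to $S(\A)$ factors through $\Lambda$, and $\deg_S S(F_v)\subset p\Lambda$. Since $X(F_v)=\pi(\cT(\cO_v))$, we conclude that $\chi_v=0$.

The subgroup $U(F)U(F_v)$ is dense in $U(\A)$, so $\chi$ vanishes on $U(\A)$. By Proposition \ref{semisimple}, it vanishes on $\tG(\A)^1$.
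\end{proof}

\section{The unipotent radical}\label{unipotent}
In this section, we prove Theorem \ref{rigidity} by expanding rigid functions along vector subquotients of $U$.

There is a series $U=U_0\supset U_1\supset\dots\supset U_r=1$ of split subgroups, normal in $\tG$, whose successive quotients are vector groups. To see this, let $U_{i+1}$ be generated by the commutators and the $p$-th powers in $U_i$. It is generated by images of affine spaces, so it has no nontrivial wound quotient and is split. A split commutative group killed by $p$ is a vector group. See \cite[Appendix B]{CGP} for these facts.

\begin{proof}[Proof of Theorem \ref{rigidity}]
We show by induction on $i$ that the $U_i(\A)$-invariant elements of $\cR$ are constant. The case $i=0$ is Proposition \ref{semisimple}. Assume the statement for $i$, and put $V=U_i/U_{i+1}$. A smooth $U_{i+1}(\A)$-invariant function $\psi$ has a Fourier expansion
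$$\psi(ug)=\sum_\eta\eta(u)\psi_\eta(g)\qquad(u\in V(\A)).$$
Here $\eta$ runs over the complex characters of $V(F)\backslash V(\A)$, and the sum is finite for each $g$ (cf.\ \cite[Section 3.1]{Wo}).

Suppose that the statement fails for $i+1$. Then $\cR$ contains a bounded smooth $U_{i+1}(\A)$-invariant function $\psi$ with $\psi_{\eta_0}\neq0$ for some $\eta_0\neq1$. After translating and scaling, we may assume that $\psi_{\eta_0}(1)=1$.

Let $g'\in\tG(\A)^1$ and $z\in V(\A)$. By Lemma \ref{closure}, the product $(R(zg')\psi)\,\overline\psi$ is rigid. Its average over $V(F)\backslash V(\A)$ is rigid and $U_i(\A)$-invariant, and hence constant. By Parseval's formula, this means that
\begin{equation}\label{parseval}
\sum_\eta\eta(gzg^{-1})\,\psi_\eta(gg')\,\overline{\psi_\eta(g)}=\sum_\eta\eta(z)\,\psi_\eta(g')\,\overline{\psi_\eta(1)}
\end{equation}
for all $g\in\tG(\A)^1$.

We first show that $\eta_0$ is fixed by $\tG(\A)^1$. Take $g'=1$. By linear independence of characters, for each $g$ there is an automorphic character $\eta$ such that $\eta(gzg^{-1})=\eta_0(z)$ for all $z$. Suppose that $g_v=1$ for some place $v$. Then $\eta$ and $\eta_0$ agree on $V(F_v)$, so they are equal by strong approximation. Elements $g$ of this kind generate $\tG(\A)^1$, since we can split off the component at a place where $g$ is integral. This proves the claim.

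Now compare the coefficients of $\eta_0(z)$ in \eqref{parseval}. We get
$$\psi_{\eta_0}(gg')\,\overline{\psi_{\eta_0}(g)}=\psi_{\eta_0}(g').$$
Thus $\chi=\psi_{\eta_0}$ is a unitary character of $G^0$, whose restriction to $V(\A)$ is $\eta_0$. It is the projection of $\psi$ to the $\eta_0$-eigenspace of $V(\A)$, so it lies in $\cR$. Its $p$-th power is rigid and $U_i(\A)$-invariant, and hence equal to $1$. So $\chi$ has order $p$, contrary to Proposition \ref{nochar}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
In this section, we sum over the cosets of $\Gamma$ in $G(F)$, and then over all multidegrees.

\subsection{Points of a given multidegree}
\begin{proof}[Proof of Theorem \ref{main}(1)]
By Theorem \ref{rigidity}, Proposition \ref{counting} applies. With \eqref{covolume} and \eqref{ball}, it gives
$$q^{-\langle y,-K_X\rangle}\,\#\{x\in\Gamma\cap W:h(x)=y\}=\frac{(\log q)^\rho\beta(X)}{\#\Sha(S)}\,[N:\Lambda]\,\tau\bigl((W\cap X^+)_y\bigr)+o(1).$$
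The main term is periodic under $\Lambda$. Its mean value is $(\log q)^\rho\beta(X)\tau(W\cap X^+)/\#\Sha(S)$.

Let $\gamma\in G(F)$. Translation by $\gamma$ acts trivially on $\Pic X$. So $x\mapsto h(\gamma x)$ is another system of heights, whose Tamagawa measure is the pullback of $\tau$. The count for the coset $\gamma\Gamma$ therefore has the same shape, with $X^+$ replaced by $\gamma X^+$ in the mean value.

The set $\gamma X^+$ consists of the adelic points at which $\cT$ has the same local classes as at $\gamma$. Let $X'$ be the union of these sets. As $\gamma$ runs over $G(F)/\Gamma$, they cover $X'$ exactly $\#\Sha(S)$ times, by \eqref{cosets}. Summing over $\gamma$, we obtain the required formula, with mean value $(\log q)^\rho\beta(X)\tau(W\cap X')$.

It remains to identify $X'$. It is closed, and it contains $X(F)$ by \eqref{cosets}. Every nonempty open and closed subset of $X'$ has positive measure, so it contains a rational point by the formula just proved. Hence $X'=\overline{X(F)}$.
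\end{proof}

\subsection{The anticanonical height}
\begin{proof}[Proof of Theorem \ref{main}(2)]
First take $H=q^{\langle h,-K_X\rangle}$, and let $W$ be open and closed. Then
$$\sum_{x\in G(F)\cap W}H(x)^{-s}=\sum_{y\in N}a(y)\,q^{-(s-1)\langle y,-K_X\rangle}.$$
The coefficients $a(y)$ are bounded by Proposition \ref{counting}. They vanish unless all $\langle y,D_\alpha\rangle$ exceed a fixed constant, and $a(y)=c_W(y)+o(1)$ as $y\to\infty$.

By Lemma \ref{boundary}, the inequalities $\langle y,D_\alpha\rangle\geq0$ define $\mathrm{Eff}(X)^\vee$, and $-K_X$ is positive on the nonzero elements of this cone. The points within a bounded distance of its boundary contribute $O((s-1)^{1-\rho})$. Comparing the sum with an integral, we get
$$\lim_{s\to1^+}(s-1)^\rho\sum_{x\in G(F)\cap W}H(x)^{-s}=\alpha^*(X)\,\beta(X)\,\tau\bigl(W\cap\overline{X(F)}\bigr).$$

By uniform approximation, the corresponding formula holds with any continuous weight on $X(\A)$. Any other adelic metric on $-K_X$ replaces $H$ by $\varphi H$ and $\tau$ by $\varphi^{-1}\tau$, for a positive continuous function $\varphi$ on $X(\A)$. Taking the weight $\varphi^{-1}$ completes the proof.
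\end{proof}

\end{document}
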